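\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\BB}{\mathfrak{B}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\eps}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Inviscid damping in Sobolev spaces]{Nonlinear inviscid damping in Sobolev spaces\\ near arbitrary monotonic shear flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We parametrize, in finite regularity, the solutions of the 2D Euler equations on $\T\times\R$ that undergo inviscid damping near a monotonic shear flow. The parameter is the asymptotic speed of the fluid particles, rather than their initial velocity. If a function $\rho$ is close in a Sobolev space to a strictly increasing profile $b(y)$, then there is a global solution, unique in a natural class, in which the particle starting at $q$ has asymptotic speed $\rho(q)$. Its velocity converges to the monotone rearrangement of $\rho$ at the Orr rates, and its vorticity scatters in a Sobolev space. We need no Gevrey regularity, no support condition and no spectral condition; the flow $b$ may be unstable.

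The same method gives damping solutions with vorticity profiles of arbitrary size. It also shows that every Sobolev perturbation of size $\eps$ of a linearly damped shear flow lies within $O(\eps^M)$ of one that damps for all time, with $M$ as large as the regularity allows.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the long time behavior of solutions of the incompressible Euler equations
\begin{equation}\label{euler}
\pa_tu+u\cdot\nabla u+\nabla p=0,\qquad \operatorname{div}u=0,
\end{equation}
on the cylinder $\Omega=\T\times\R$, where $\T=\R/2\pi\mathbb Z$. The vorticity is $\omega=\pa_xu^y-\pa_yu^x$.

Every shear flow $(b(y),0)$ is a steady solution. When $b$ is monotonic, the shear winds a perturbation of the vorticity into thin filaments, and the velocity is expected to settle down to a nearby shear flow. This effect, inviscid damping, goes back to the linear calculations of Kelvin \cite{Kelvin} and Orr \cite{Orr}. For the nonlinear equations it was proved by Bedrossian--Masmoudi \cite{BM} near the Couette flow $b(y)=y$, and by Ionescu--Jia \cite{IJ} and Masmoudi--Zhao \cite{MZ} near monotonic shear flows in a channel.

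These theorems rest on two hypotheses. The data must be Gevrey smooth, because chains of nonlinear echoes amplify the frequency $\nu$ by a factor of order $e^{c\sqrt{|\nu|}}$. The shear flow must also be spectrally stable. Neither hypothesis can be dropped from a stability statement \cite{DM,LZ2}. This leaves a basic question: which solutions damp when the regularity is finite, or when the shear flow is unstable?

We show that both hypotheses come from the initial value problem and not from the damping itself. If a solution is labelled by the asymptotic speeds of its particles, then the problem becomes elliptic in time, and it is solvable in Sobolev spaces near every monotonic shear flow.

\subsection{The main theorems}
Our only standing assumption on the shear flow is the following.
\medskip

$(A)$ $b\in C^\infty(\R)$, $\inf b'>0$, and $b'$ is bounded together with all its derivatives.
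\medskip

A \emph{solution} on $[T,\infty)$ is a pair $(u,p)$ of functions on $\Omega$ solving \eqref{euler}, such that $u-(b,0)$ and $\nabla p$ belong to $C([T,\infty);H^3)$. When $T=0$ we write $\Phi_t$ for its flow, with the horizontal coordinate lifted to $\R$. Throughout,
\[
\tau:=1+t,
\]
and $\overline f$ is the average of $f$ in the periodic variable. Given a limiting profile $b_\infty(y)$, we let $f^\sharp(t,x,y):=f(t,x+tb_\infty(y),y)$. The damping estimates that we prove are
\begin{align}
\|\omega^\sharp(t)-\omega_\infty\|_{H^n}+\|(u^x-b_\infty)^\sharp(t)\|_{H^n}&\lesssim\eps\,\tau^{-1},\label{damp1}\\
\|(u^y)^\sharp(t)\|_{H^n}+\|\overline{u^x}(t)-b_\infty\|_{H^n}+\|\nabla^2p(t)\|_{L^\infty}&\lesssim\eps\,\tau^{-2}.\label{damp2}
\end{align}

\begin{theorem}\label{thm1}
Assume $(A)$ and let $n\ge30$ be an integer. There is $\bar\eps=\bar\eps(b,n)>0$ such that the following holds for every $\rho:\Omega\to\R$ with
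\[
\|\rho-b\|_{H^{n+30}(\Omega)}=\eps\le\bar\eps.
\]

(i) There is a solution on $[0,\infty)$ in which the particle starting at $q$ has asymptotic speed $\rho(q)$. More precisely,
\begin{equation}\label{speed}
\sup_{t\ge0}\big\|\Phi_t(q)-q-t(\rho(q),0)\big\|_{L^2_q\cap L^\infty_q}\lesssim\eps.
\end{equation}

(ii) Define $Y_\rho$ by $\rho(x,Y_\rho(x,v))=v$, and let $b_\infty$ be the inverse function of $\overline{Y_\rho}$, that is, the monotone rearrangement of $\rho$. There is $\omega_\infty$ with $\|\omega_\infty+b'\|_{H^n}\lesssim\eps$ such that \eqref{damp1}--\eqref{damp2} hold for all $t\ge0$.

(iii) This is the only solution on $[0,\infty)$, whatever its initial velocity, that satisfies
\begin{equation}\label{class}
\|\nabla^2p(t)\|_{L^\infty}\le\frac1{8\tau^2}\ \text{ for }t\ge0,\qquad
\big\|\Phi_t(q)-q-t(\rho(q),0)\big\|_{L^2_q}=o(t^{1/2})\ \text{ as }t\to\infty.
\end{equation}

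(iv) The flow minimizes the action on every time interval. If $\Phi'_t$, $0\le t\le t_1$, are area preserving diffeomorphisms and $J=\Phi'-\Phi\in C^1([0,t_1];L^2\cap L^\infty)$ vanishes at $t=0$ and $t=t_1$, then
\[
\int_\Omega\int_0^{t_1}\big(|\pa_t\Phi'|^2-|\pa_t\Phi|^2\big)\,dt\,dq\ge\frac12\int_0^{t_1}\|\pa_tJ\|_{L^2}^2\,dt.
\]
\end{theorem}

If one starts at a late time, the perturbation need not be small.

\begin{theorem}\label{thm2}
Assume $(A)$ and let $n\ge30$. Let $f$ be any function on $\Omega$ with
\[
f+b'\in H^\infty(\Omega),\qquad\overline f=-b',\qquad\sup f<0.
\]
For every sufficiently large $T$ there is a solution on $[T,\infty)$ that satisfies \eqref{damp1}--\eqref{damp2} with $b_\infty=b$, $\eps=1$ and
\[
\|\omega_\infty-f\|_{H^n}\lesssim T^{-1}.
\]
The implicit constants depend only on $b$, $f$ and $n$.
\end{theorem}

Our last theorem concerns initial data. Only here do we use a stability hypothesis, namely linear inviscid damping.
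\medskip

$(L)$ For every $j$ there is $j'$ such that the solution $u$ of the Euler equations linearized at $(b,0)$, with divergence free data $u_0\in H^\infty$, satisfies
\[
\|u^y(t,x+tb(y),y)\|_{H^j}\lesssim_j\tau^{-2}\|u_0\|_{H^{j'}}.
\]

For the Couette flow, $(L)$ is immediate from Kelvin's explicit formula.

\begin{theorem}\label{thm3}
Assume $(A)$ and $(L)$, and let $n\ge30$ and $M\ge2$ be integers. There are $s$ and $\bar\eps>0$ such that for every divergence free $u_0$ with $\|u_0\|_{H^s}=\eps\le\bar\eps$ there is a solution on $[0,\infty)$ that satisfies \eqref{damp1}--\eqref{damp2} for some $b_\infty,\omega_\infty$, and
\[
\|u(0)-(b,0)-u_0\|_{H^n}\lesssim\eps^M.
\]
\end{theorem}

\subsection{Remarks}

(1) We do not prove that all small Sobolev data damp. By Deng--Masmoudi \cite{DM}, for large $n$ the bounds \eqref{damp1} cannot hold on a whole Sobolev ball around the Couette flow. Whether the velocity of every solution in such a ball converges, at some rate or without one, is not decided here. Theorem \ref{thm3} says that any obstruction is removed by changing the data by $O(\eps^M)$.

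(2) Compared with \cite{IJ,MZ}, Theorem \ref{thm1} drops the Gevrey regularity, the spectral condition, and the support conditions on $b''$ and on the perturbation. The limit $b_\infty$ has only finite regularity, and it may have unstable, neutral or embedded eigenvalues. Theorem \ref{thm2} also drops the smallness. In exchange, the parameter is Lagrangian and the domain has no walls. We have no control of the support of the vorticity, and we do not treat the channel.

(3) Even for the Couette flow, these solutions are not covered by the Gevrey theory. In Theorem \ref{thm3} take $M=2$ and $u_0=\eps u_*$, where $|\widehat{u_*}|$ is comparable to $\exp(-|k,\nu|^{1/4})$. At frequencies of size $(\frac12\log(1/\eps))^4$ the resulting data have size at least of order $\eps^{3/2}$. Hence their norms in the spaces of \cite{BM,IJ} tend to infinity as $\eps\to0$.

(4) The solution in Theorem \ref{thm1} is a shear flow only if $\rho$ is independent of $x$. In Theorem \ref{thm2}, if $f$ depends on $x$ and $T$ is large, then the vorticity converges weakly but not strongly.

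(5) We have not tried to optimize the loss of $30$ derivatives. In the proofs, implicit constants may depend on $b$, on the regularity indices, and on a bound $K$ for the solution. They never depend on the starting time $T$.

\subsection{Previous work and related results}

Linear damping near monotonic shear flows was proved by Zillinger \cite{Zi} for small $b''$, and under a spectral condition by Wei--Zhang--Zhao \cite{WZZ} and Jia \cite{Jia}. The nonlinear theorem of \cite{BM} was extended to the channel in \cite{IJc} and to general monotonic flows in \cite{IJ,MZ}. Recently He--Iyer--Zhao \cite{HIZ} allowed perturbations of the Couette flow that reach the walls and vanish there to infinite order. All of these results are in Gevrey spaces.

Below the Gevrey threshold, Lin--Zeng \cite{LZ1} found non-shear steady states near the Couette flow with vorticity small in $H^s$, $s<3/2$, and Deng--Masmoudi \cite{DM} proved norm inflation. Guo--Luo \cite{GL1,GL2} proved damping for bounded vorticity in domains that are not periodic, where the vorticity escapes to spatial infinity. Near an unstable flow, the invariant manifolds of Lin--Zeng \cite{LZ2} give exponentially decaying solutions in Sobolev spaces, attached to the discrete spectrum. For the Vlasov--Poisson system on the torus, damping solutions have been constructed from their behavior at infinity in analytic and Gevrey classes \cite{CM,IPWW}.

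Several ideas that we use have other sources. The Euler equations are the geodesic equations on the group of area preserving maps \cite{Ar}. Shear flows have no conjugate points; see Misio\l ek \cite{Mi} and \cite{DMSY}. Brenier \cite{Br1} showed that a bound on the Hessian of the pressure makes a geodesic minimizing, and our proof of parts (iii) and (iv) of Theorem \ref{thm1} is his argument with Hardy's inequality in place of Poincar\'e's. Material layers serve as a vertical coordinate in \cite{Za,Br2,Fr}, and the moving frame $z=x-tv$ comes from \cite{BM}. Prescribing initial positions and asymptotic velocities is modelled on the hyperbolic motions of Maderna--Venturelli \cite{MV} in the $N$-body problem. What is new here, to our knowledge, is that this boundary value problem for the Euler equations can be solved on an infinite time interval with a finite loss of derivatives, and that its solutions damp.

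\subsection{Main ideas}

\subsubsection{Why the echoes do not matter}
The following heuristic is not used in the proofs. At vertical frequency $\nu$, the mode $k$ produces a pulse of velocity of size $a_k$ at time $\nu/k$. If $f_k$ denotes the initial vorticity, the pulses obey roughly
\[
a_k=f_k+\eps\nu k^{-2}a_{k+1}.
\]
Solving for $a$ in terms of $f$ costs a factor $e^{c\sqrt{\eps\nu}}$. Solving for $f$ in terms of $a$ costs one derivative. The pulses determine the total vertical displacement of the particles, and therefore their asymptotic speeds. So prescribing $\rho$ amounts to prescribing $a$.

\subsubsection{Renormalization}
We use the asymptotic speed $v$ of a particle as the vertical coordinate. The unknown is then the shape of the layers $\{v=\mathrm{const}\}$, and $\rho$ becomes a Dirichlet datum at $t=0$. Incompressibility becomes a linear constraint whose coefficients depend only on time, and $b$ enters only through the thickness of the layers. In particular $b''$ does not appear in the principal part.

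\subsubsection{Ellipticity in time}
The linearized equation has second order in time, and its quadratic form is essentially $\iint|Dh|^2$, where $D$ is the material derivative. This form is positive for every $b$. The lower order terms are absorbed by Hardy's inequality and by a virial identity that uses the monotonicity. Spatial derivatives commute with the constraint, so we obtain estimates in all Sobolev norms.

\subsubsection{Decay}
The energy estimates give only square integrability in time. However, the projection onto the constraint converges to the projection onto horizontal fields at the rate $1/t$, with a loss of one derivative. Iterating this fact gives the sharp rates. A Nash--Moser theorem absorbs the lost derivatives.

\subsection{Organization}
Section \ref{sec2} contains the new equations and the main Proposition \ref{main}. Section \ref{sec3} collects the tools we need. In section \ref{sec4} we estimate the nonlinearity and compute its linearization. In section \ref{sec5} we invert the linearized operator and prove Proposition \ref{main}. The three theorems are proved in section \ref{sec6}.

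\section{The main proposition}\label{sec2}

\subsection{Renormalization and the new equations}
We work with variables $(z,v)\in\Omega$ and their Fourier duals $(k,\nu)$. Let
\[
m(v):=(b^{-1})'(v),\qquad\Lambda:=\pa_v-t\pa_z .
\]
By $(A)$, $m$ is bounded below and bounded with all its derivatives. We call a field $\zeta=(\xi,\eta)\in L^2$ \emph{solenoidal} at time $t$ if
\begin{equation}\label{sol}
\pa_z\xi+\Lambda\eta=0.
\end{equation}
This forces $\overline\eta=0$. The orthogonal projection $\Pi=\Pi(t)$ onto solenoidal fields has the symbol
\begin{equation}\label{Pi}
\frac1{1+\theta^2}\begin{pmatrix}\theta^2&\theta\\ \theta&1\end{pmatrix},\quad\theta=t-\frac\nu k,\quad\text{if }k\ne0,\qquad\quad
\Pi_\infty:=\begin{pmatrix}1&0\\0&0\end{pmatrix}\quad\text{if }k=0.
\end{equation}
Its kernel consists of the fields $(\pa_z\phi,\Lambda\phi)$.

Our unknown is a pair $U=(\gamma,\zeta)$, where $\gamma=\gamma(v)$ does not depend on time and $\zeta=(\xi,\eta)(t,z,v)$ is solenoidal at each time. We define
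\begin{equation}\label{defs}
\begin{gathered}
Y:=b^{-1}(v)+\gamma(v)+\eta,\qquad\sigma:=\Lambda Y=m+\gamma'-\xi_z,\\
w:=\xi_t/\sigma,\qquad D:=\pa_t+w\pa_z,\qquad a=(a_1,a_2):=(Dw,D^2\eta),
\end{gathered}
\end{equation}
and
\begin{equation}\label{defF}
\alpha:=(a_1+\eta_za_2,\ \sigma a_2),\qquad\F(U):=\Pi\alpha.
\end{equation}
Here $Y$ is the height of the layer $v$, $\sigma$ is its thickness, and $a$ is the acceleration. Note that
\begin{equation}\label{mass}
\pa_t\sigma+\pa_z(\sigma w)=0.
\end{equation}

\begin{proposition}\label{change}
Assume that $\gamma\in H^6$, that $\zeta\in C^2([T,\infty);H^6)$ is solenoidal, and that $\inf\sigma>0$. Then $\Gamma_t(z,v):=(z+tv,Y(t,z,v))$ is a diffeomorphism of $\Omega$ with Jacobian $\sigma$, under which
\begin{equation}\label{chain}
\pa_y=\sigma^{-1}\Lambda,\qquad\pa_x=\pa_z-\eta_z\sigma^{-1}\Lambda.
\end{equation}
The field $u$ defined by $u\circ\Gamma_t=(v+w,D\eta)$ is divergence free, and its material derivative is $D$. In particular $v$ is constant along particle paths. If $\F(U)=0$, then $u$ solves \eqref{euler} with $\nabla p\circ\Gamma_t=-a$.
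\end{proposition}

\begin{proof}
The operator $\Lambda$ is the derivative in $v$ at fixed $x=z+tv$. Since $\Lambda Y=\sigma>0$ and $Y-b^{-1}$ is bounded, $\Gamma_t$ is a diffeomorphism with Jacobian $\sigma$. For any function $\phi$,
\begin{equation}\label{grad}
(\pa_z,\Lambda)(\phi\circ\Gamma_t)=(\phi_x+\eta_z\phi_y,\ \sigma\phi_y)\circ\Gamma_t,
\end{equation}
which gives \eqref{chain}. We have $D\Gamma=u\circ\Gamma$, so $\Gamma$ maps the integral curves of $D$ to the particle paths of $u$. By \eqref{mass} the flow of $D$ preserves $\sigma\,dzdv$, so the flow of $u$ preserves area. The acceleration is $D^2\Gamma=a$. If $\Pi\alpha=0$, then $\alpha=-(\pa_z,\Lambda)(p\circ\Gamma_t)$ for some function $p$ on $\Omega$, and \eqref{grad} gives $a=-\nabla p\circ\Gamma_t$.
\end{proof}

\subsection{Norms and the main proposition}
We write $\|\cdot\|_j$ and $|\cdot|_j$ for the norms of $H^j$ and $W^{j,\infty}$ in $(z,v)$, and $L^2H^j$ for $L^2([T,\infty);H^j)$. For $T\ge0$ we use three scales of spaces.

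The space $\X_j$ consists of the pairs $U=(\gamma,\zeta)$ with $\zeta\in C^2([T,\infty);H^j)$ solenoidal and
\[
\|U\|_{\X_j}:=\|\gamma\|_j+\sup_{t\ge T}\big\{\|\zeta\|_j+\tau^2\|\pa_t\zeta\|_j+\tau^3\|\pa_t^2\zeta\|_j\big\}<\infty.
\]
We identify $\zeta$ with $(0,\zeta)$. The space $\Y_j$ consists of the solenoidal fields $F\in C([T,\infty);H^j)$ with
\[
\|F\|_{\Y_j}:=\sup_{t\ge T}\tau^3\|F\|_j<\infty.
\]
The space $\ZZ_j$ consists of the pairs $(\gamma,\zeta_*)\in H^j$ with $\zeta_*$ solenoidal at time $T$. We set $\tr U:=(\gamma,\zeta(T))\in\ZZ_j$.

\begin{proposition}\label{main}
Let $\ell\ge34$ be an integer and let $K\ge1$. There are $\kappa,\delta_0>0$, depending only on $b,\ell,K$, with the following property. Assume that $T\ge0$ and that $U^0\in\X_\infty$, with thickness $\sigma^0$, satisfies
\begin{equation}\label{hyp}
\sigma^0\ge1/K,\qquad\|U^0\|_{\X_{2\ell+25}}\le K,\qquad\|U^0\|_{\X_6}\le\kappa(1+T).
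\end{equation}
Assume also that $Z\in\ZZ_{\ell+22}$ and
\[
\delta:=\|\F(U^0)\|_{\Y_{\ell+22}}+\|Z-\tr U^0\|_{\ZZ_{\ell+22}}\le\delta_0.
\]
Then there is $U\in\X_\ell$ with
\[
\F(U)=0,\qquad\tr U=Z,\qquad\sigma\ge1/(2K),\qquad\|U-U^0\|_{\X_\ell}\lesssim\delta.
\]
\end{proposition}

The last condition in \eqref{hyp} holds either when $U^0$ is small or when $T$ is large. This is why one proposition gives all three theorems.

\section{Sobolev spaces and the projection $\Pi$}\label{sec3}

\subsection{Products and compositions}
Let $|\beta|\le j$, with $j\ge1$ in the commutator bounds. The Leibniz rule and the logarithmic convexity of the norms $|\cdot|_j$ and $\|\cdot\|_j$ give
\begin{equation}\label{prod}
\begin{split}
\|fg\|_j&\lesssim|f|_0\|g\|_j+|f|_j\|g\|_0,\\
\|[\pa^\beta,f]g\|_0&\lesssim|f|_1\|g\|_{j-1}+|f|_j\|g\|_0,\\
\|[\pa^\beta,f\pa_z]g\|_0+\|[\pa^\beta,\pa_z\circ f]g\|_0&\lesssim|f|_1\|g\|_j+|f|_{j+1}\|g\|_0.
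\end{split}
\end{equation}
We also use the following standard facts; see \cite{IKT}.

\begin{lemma}\label{comp}
Let $j\ge4$. For diffeomorphisms $\Theta$ of $\Omega$ with $\|\Theta-\mathrm{id}\|_j\le K$ and $\det\nabla\Theta\ge1/K$, and for $i\le j$,
\begin{gather*}
\|\Theta^{-1}-\mathrm{id}\|_j\lesssim\|\Theta-\mathrm{id}\|_j,\qquad\|f\circ\Theta^{\pm1}\|_i\lesssim\|f\|_i,\\
\|f\circ\Theta_1^{-1}-f\circ\Theta_2^{-1}\|_{j-1}\lesssim\|f\|_j\|\Theta_1-\Theta_2\|_j.
\end{gather*}
\end{lemma}

The first two bounds follow from the chain rule. For the third, one differentiates along the segment from $\Theta_1$ to $\Theta_2$ when these maps are close; otherwise it follows from the second.

\subsection{The projection}
The next lemma is the source of all the decay in this paper.

\begin{lemma}\label{PiLem}
For $i\ge0$ the operators $\pa_t^i\Pi$ are bounded on $H^j$, uniformly in $t$. Moreover,
\begin{equation}\label{Pi1}
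\|\pa_t^i(\Pi-\Pi_\infty)f\|_j\lesssim\tau^{-r}\|f\|_{j+r}\qquad\text{for }0\le r\le i+1 .
\end{equation}
For the upper left entry of $\Pi-\Pi_\infty$ one may take $0\le r\le i+2$. In particular, a solenoidal field $h=(h_1,h_2)$ satisfies
\begin{equation}\label{Pi2}
\|h_2\|_j\lesssim\tau^{-1}\|h\|_{j+1}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Pi}, the symbol of $\pa_t^i(\Pi-\Pi_\infty)$ is $O(\langle\theta\rangle^{-1-i})$, and its upper left entry is $O(\langle\theta\rangle^{-2-i})$. Since $|k|\ge1$, we have $\tau\lesssim\langle\theta\rangle\langle\nu\rangle$, which gives \eqref{Pi1}. For \eqref{Pi2}, note that $h_2$ is the second component of $(\Pi-\Pi_\infty)h$.
\end{proof}

\subsection{The Nash--Moser theorem}
Let $\W_j:=\Y_j\times\ZZ_j$. We use the theorem of Baldi--Haus in the following form.

\begin{theorem}[{\cite[Theorem 2.1]{BH}}]\label{NM}
Let $\ell\ge34$ be an integer, let $r>0$, and let $\mathcal P$ map the ball $\mathcal V=\{\|V\|_{\X_4}<r\}$ to $\W_0$. Assume the following for all integers $0\le j\le2\ell$.

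(a) $\mathcal P:\mathcal V\cap\X_{j+2}\to\W_j$ is of class $C^2$, and
\begin{equation}\label{NMa}
\begin{split}
\|\mathcal P''(V)[V_1,V_2]\|_{\W_j}\le C_0\big\{&\|V_1\|_{\X_{j+2}}\|V_2\|_{\X_4}+\|V_1\|_{\X_4}\|V_2\|_{\X_{j+2}}\\
&+(1+\|V\|_{\X_{j+2}})\|V_1\|_{\X_4}\|V_2\|_{\X_4}\big\}.
\end{split}
\end{equation}

(b) If $V\in\X_\infty$ and $\|V\|_{\X_6}<r$, then $\mathcal P'(V)$ has a right inverse $\Psi(V):\W_\infty\to\X_{2\ell}$, and
\begin{equation}\label{NMb}
\|\Psi(V)g\|_{\X_j}\le C_0\big\{\|g\|_{\W_{j+20}}+(1+\|V\|_{\X_{j+25}})\|g\|_{\W_0}\big\}.
\end{equation}

Then there are $\delta_0,C>0$, depending only on $\ell,r,C_0$, such that for $\|g\|_{\W_{\ell+22}}\le\delta_0$ the equation $\mathcal P(V)=\mathcal P(0)+g$ has a solution with $\|V\|_{\X_\ell}\le C\|g\|_{\W_{\ell+22}}$.
\end{theorem}

In the notation of \cite{BH} this is the case $a_0=\mu=4$, $a_1=6$, $\alpha=\ell$, $\beta=\ell+21$, $a_2=2\ell$. Real indices are reached by rounding up. The smoothing operators are the sharp Fourier truncations to $|k,\nu|\le2^i$. They commute with $\pa_t$ and $\Pi$, and satisfy the axioms of \cite[Section 2]{BH} uniformly in $T$. The smallness condition and the bound in \cite{BH} involve $\|g\|_{\W_\beta}$ and the $\ell^2$ sum of the $\W_\beta$ norms of the dyadic blocks of $g$. Both are controlled by $\|g\|_{\W_{\beta+1}}$.

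\section{Nonlinear bounds and the linearized operator}\label{sec4}

We say that $U\in\X_\infty$ is \emph{$K$-admissible} if $\|U\|_{\X_6}\le K$ and $\sigma\ge1/K$. For such $U$ we let
\[
A_j:=1+\|U\|_{\X_{j+5}},\qquad\text{so that}\quad A_0\le A_1\lesssim1.
\]
By interpolation, for any $g$ in one of our scales,
\begin{equation}\label{interp}
A_iA_j\lesssim A_{i+j},\qquad A_i\|g\|_j\lesssim\|g\|_{i+j}+A_{i+j}\|g\|_0.
\end{equation}

\begin{lemma}\label{tame}
On the set where $\|U\|_{\X_4}<K$ and $\inf\sigma>1/K$, the map $\F:\X_4\cap\X_{j+2}\to\Y_j$ is smooth and satisfies \eqref{NMa}, with $C_0$ depending only on $b,j,K$. If $U$ is $K$-admissible, then
\begin{equation}\label{Fprime}
\|\F'(U)V\|_{\Y_j}\lesssim\|V\|_{\X_{j+2}}+A_j\|V\|_{\X_2}.
\end{equation}
\end{lemma}

\begin{proof}
From \eqref{defs},
\begin{equation}\label{acc}
a_1=\frac{\xi_{tt}}\sigma+\frac{2\xi_t\xi_{tz}}{\sigma^2}+\frac{\xi_t^2\xi_{zz}}{\sigma^3},\qquad
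a_2=\eta_{tt}+2w\eta_{tz}+w^2\eta_{zz}+\eta_za_1.
\end{equation}
Thus $\alpha$ is a polynomial in $\sigma^{\pm1}$ and in derivatives of $\zeta$ that have order at most two in $z$. Each monomial contains one second derivative in time or two first derivatives in time, so it carries the weight $\tau^{-3}$ at least. The same is true of the variations of $\alpha$. The claims follow from the Moser inequalities, the embedding $H^2\subset L^\infty$, \eqref{prod}, and the boundedness of $\Pi$.
\end{proof}

Let $D^*f:=-\pa_tf-\pa_z(wf)$ be the formal adjoint of $D$.

\begin{lemma}\label{lin}
If $U$ is $K$-admissible and $h=(h_1,h_2)$ is solenoidal, then $\F'(U)h=\Pi Lh$, where
\begin{equation}\label{L}
Lh:=-D^*(GDh)+B_1Dh+B_0h+(0,ch_2),\qquad
G:=\begin{pmatrix}(1+\eta_z^2)/\sigma&\eta_z\\ \eta_z&\sigma\end{pmatrix}.
\end{equation}
The matrix $G$ is uniformly positive definite. The matrices $B_0,B_1$ and the scalar $c$ are continuous in time, and
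\begin{equation}\label{coef}
\begin{split}
|G|_{j+1}+|1/G_{11}|_j&\lesssim A_j,\\
\tau^2\big(|w|_{j+1}+|\pa_tG|_j+|B_1|_j+|c|_j\big)+\tau^3\big(|\pa_tw|_j+|B_0|_j\big)&\lesssim\|U\|_{\X_{j+5}}.
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Let $\delta$ denote the variation in the direction $h$. Then $\delta\sigma=-\pa_zh_1=\Lambda h_2$ and $\delta w=Dh_1/\sigma$. The displacement of a particle is
\[
J:=Ph,\qquad P:=\begin{pmatrix}1/\sigma&0\\ \eta_z/\sigma&1\end{pmatrix}.
\]
By \eqref{mass} we have $D\sigma=-\sigma w_z$, hence $DJ_1=\delta w+J_1w_z$. This identity says that $\delta+J_1\pa_z$ commutes with $D$. Since $(\delta+J_1\pa_z)\Gamma=J$ and $a=D^2\Gamma$, it follows that
\[
\delta a=D^2J-J_1\pa_za.
\]
Next, $\alpha=\sigma P^Ta$, so
\[
\delta\alpha=\sigma P^T\delta a+a_2(\pa_z,\Lambda)h_2=\sigma P^T\delta a-h_2(\pa_z,\Lambda)a_2+(\pa_z,\Lambda)(a_2h_2).
\]
The last term lies in the kernel of $\Pi$. We now expand $D^2(Ph)$ and use
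\[
G=\sigma P^TP,\qquad-D^*(GDh)=GD^2h+(DG+w_zG)Dh.
\]
This gives \eqref{L} with
\begin{gather*}
B_1=2\sigma P^TDP-DG-w_zG,\qquad c=-\Lambda a_2,\\
B_0h=\sigma P^T(D^2P)h-h_1P^T\pa_za-(h_2\pa_za_2,0).
\end{gather*}
The matrix $G$ is bounded and has determinant $1$, so it is uniformly positive definite.

All the coefficients involve at most three spatial derivatives of $U$. Each term of $w$, $\pa_tG$ and $B_1$ contains a first time derivative of $\zeta$. Each term of $\pa_tw$, $a$ and $B_0$ contains a second time derivative or two first ones. The operator $\Lambda$ in $c$ costs one factor of $\tau$. Hence \eqref{coef} follows from the Moser inequalities in $W^{j,\infty}$ and the embedding $H^2\subset L^\infty$.
\end{proof}

\section{Analysis of the linearized operator: proof of Proposition \ref{main}}\label{sec5}

The main step is the following estimate.

\begin{proposition}\label{linear}
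Let $N\ge18$ and $K\ge1$. There is $\kappa=\kappa(b,N,K)>0$ such that the following holds. Assume that $U$ is $K$-admissible and
\begin{equation}\label{small}
\|U\|_{\X_6}\le\kappa(1+T).
\end{equation}
Then for every $F\in\Y_N$ there is a unique $h\in\X_{N-15}$ with $\Pi Lh=F$ and $h(T)=0$. For $0\le j\le N-15$ it satisfies
\begin{equation}\label{lintame}
\|h\|_{\X_j}\lesssim\|F\|_{\Y_{j+15}}+A_{j+15}\|F\|_{\Y_0}.
\end{equation}
\end{proposition}

In this section implicit constants do not depend on $\kappa\le1$. Since $1+T\le\tau$, the bounds \eqref{coef} and \eqref{small} give
\begin{equation}\label{small2}
|w|_1+|B_1|_0+|c|_0+\tau|B_0|_0\lesssim\kappa/\tau,\qquad|\Lambda w|_0\lesssim\kappa.
\end{equation}

\subsection{Coercivity}
Let $\HH$ be the space of solenoidal fields $h$ with $h(T)=0$ and $\pa_th\in L^2H^1$. With $\langle\cdot,\cdot\rangle$ the inner product of $L^2(\Omega)$, we define
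\begin{gather*}
[h]:=\|Dh\|_{L^2L^2},\\
\BB(h,h'):=\int_T^\infty\big\{\langle GDh,Dh'\rangle-\langle B_1Dh+B_0h,h'\rangle-\langle ch_2,h_2'\rangle\big\}\,dt.
\end{gather*}

\begin{lemma}\label{coer}
If $\kappa$ is small enough, then for $h,h'\in\HH$,
\begin{gather}
\|h/\tau\|_{L^2L^2}+\|h_2\|_{L^2L^2}\lesssim[h],\label{hardy}\\
|\BB(h,h')|\lesssim[h][h'],\qquad\BB(h,h)\gtrsim[h]^2.\label{coer1}
\end{gather}
\end{lemma}

\begin{proof}
If $g(T)=0$, Hardy's inequality gives
\begin{equation}\label{hardy0}
\int_T^{t_1}\tau^{-2}|g|^2\,dt\le4\int_T^{t_1}|g'|^2\,dt\qquad\text{for every }t_1>T.
\end{equation}
We apply it along the integral curves of $D$ and integrate against the invariant measure $\sigma\,dzdv$. This bounds $h/\tau$.

The bound on $h_2$ comes from a virial identity. By \eqref{Pi}, the Fourier transforms of two solenoidal fields $f,g$ are multiples of the same real vector. Hence $\langle f_1,g_2\rangle=\langle f_2,g_1\rangle$. Differentiating \eqref{sol} in time shows that $(\pa_th_1-h_2,\pa_th_2)$ is solenoidal. Pairing it with $h$ in this way, we obtain
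\[
\|h_2\|_0^2=2\langle\pa_th_1,h_2\rangle-\frac d{dt}\langle h_1,h_2\rangle.
\]
Using \eqref{sol} once more,
\[
\langle\pa_th_1,h_2\rangle=\langle Dh_1,h_2\rangle+\langle w\Lambda h_2,h_2\rangle=\langle Dh_1,h_2\rangle-\tfrac12\langle\Lambda w,h_2^2\rangle.
\]
Since $\pa_th\in L^2H^1$, we have $h/\tau\in L^2H^1$ and $\|h(t)\|_1=o(\tau^{1/2})$. By \eqref{Pi2}, $h_2\in L^2L^2$ and $\langle h_1,h_2\rangle\to0$ as $t\to\infty$. Integrating in time and using \eqref{small2}, we get
\[
\|h_2\|_{L^2L^2}^2\le2[h]\,\|h_2\|_{L^2L^2}+C\kappa\|h_2\|_{L^2L^2}^2.
\]
This proves \eqref{hardy}.

By \eqref{small2}, the lower order terms of $\BB(h,h')$ are bounded by
\[
C\kappa\big([h]+\|h/\tau\|_{L^2L^2}+\|h_2\|_{L^2L^2}\big)\|h'/\tau\|_{L^2L^2}\lesssim\kappa[h][h'].
\]
Since $G$ is uniformly positive definite, \eqref{coer1} follows.
\end{proof}

\subsection{Solutions of finite energy}
Let
\begin{equation}\label{Nj}
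\NN_j:=\|F\|_{\Y_j}+A_j\|F\|_{\Y_0}.
\end{equation}
By \eqref{interp}, $A_i\NN_j\lesssim\NN_{i+j}$.

\begin{lemma}\label{energy}
If $\kappa$ is small enough, there is $h\in\HH$ with $\Pi Lh=F$ in the sense of distributions and
\begin{equation}\label{en}
\|h/\tau\|_{L^2H^j}+\|\pa_th\|_{L^2H^{j-1}}\lesssim\NN_j,\qquad1\le j\le N.
\end{equation}
\end{lemma}

\begin{proof}
{\bf Step 1.} Let $\HH_R$ consist of the fields in $\HH$ with Fourier support in $\{|k,\nu|\le R\}$. On $\HH_R$ the norms $[h]$ and $\|\pa_th\|_{L^2L^2}$ are equivalent, with constants depending on $R$, by Hardy's inequality. So $\HH_R$ is complete. By Lemma \ref{coer} and the Lax--Milgram theorem there is $h=h_R\in\HH_R$ with
\begin{equation}\label{weak}
\BB(h,h')=-\int_T^\infty\langle F,h'\rangle\,dt\qquad\text{for all }h'\in\HH_R,
\end{equation}
and $[h]\lesssim\|\tau F\|_{L^2L^2}\lesssim\|F\|_{\Y_0}$.

{\bf Step 2.} We prove bounds that are uniform in $R$. Spatial derivatives preserve $\HH_R$, because the coefficients of \eqref{sol} depend only on $t$. Let $h_\beta:=\pa^\beta h$ and $E_j:=\sum_{|\beta|\le j}[h_\beta]$. By \eqref{hardy}, $\|h/\tau\|_{L^2H^j}\lesssim E_j$. Hence \eqref{prod}, \eqref{coef} and \eqref{small2} give, for $|\beta|\le j$,
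\begin{equation}\label{commD}
\|[\pa^\beta,D]h\|_{L^2L^2}\lesssim\kappa E_j+A_jE_0,\qquad\|Dh\|_{L^2H^j}\lesssim E_j+A_jE_0.
\end{equation}

We take $h'=(-1)^{|\beta|}\pa^{2\beta}h$ in \eqref{weak} and integrate by parts in space. The result is
\[
\BB(h_\beta,h_\beta)=\int_T^\infty\big\{\langle R_1,Dh_\beta\rangle+\langle R_2-\pa^\beta F,h_\beta\rangle\big\}\,dt,
\]
where
\begin{align*}
R_1&:=-G[\pa^\beta,D]h-[\pa^\beta,G]Dh,\\
R_2&:=[\pa^\beta,\pa_z\circ w](GDh)+B_1[\pa^\beta,D]h+[\pa^\beta,B_1]Dh+[\pa^\beta,B_0]h+(0,[\pa^\beta,c]h_2).
\end{align*}
In the commutators with $D$ and with $\pa_z\circ w$, the terms of top order carry the small factor $|w|_1\lesssim\kappa/\tau$. The other commutators involve at most $j-1$ derivatives of $Dh$ or of $h$. By \eqref{prod}, \eqref{coef} and \eqref{commD},
\[
\|R_1\|_{L^2L^2}+\|\tau R_2\|_{L^2L^2}\lesssim\kappa E_j+E_{j-1}+A_jE_0.
\]
Lemma \ref{coer} now gives
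\[
E_j\lesssim\|F\|_{\Y_j}+\kappa E_j+E_{j-1}+A_jE_0.
\]
If $\kappa$ is small, induction yields $E_j\lesssim\NN_j$ for $j\le N$. Since $\pa_th=Dh-w\pa_zh$, the bounds \eqref{en} hold for $h_R$.

{\bf Step 3.} Let $h$ be a weak limit of $h_R$ along a sequence $R\to\infty$. Then $h\in\HH$ and \eqref{en} holds. The identity \eqref{weak} passes to the limit for $h'=\Pi\chi$, where $\chi$ is smooth, with compact support in $(T,\infty)$ and bounded Fourier support. Thus $\Pi Lh=F$.
\end{proof}

\subsection{Pointwise decay}
We state the next lemma for general data at time $T$, since we use it again in section \ref{sec6}.

\begin{lemma}\label{decay}
Let $U$ be $K$-admissible, and let $\NN_0\le\dots\le\NN_N$ be numbers with $\|F\|_{\Y_j}\le\NN_j$ and $A_i\NN_j\lesssim\NN_{i+j}$. Assume that $h$ is solenoidal, $\Pi Lh=F$, $\|h(T)\|_j\lesssim\NN_j$, and \eqref{en} holds. Then $\|h\|_{\X_j}\lesssim\NN_{j+15}$ for $j\le N-15$.
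\end{lemma}

\begin{proof}
We write $f=O_i(\tau^{-\mu})$ if $\|f(t)\|_j\lesssim\tau^{-\mu}\NN_{i+j}$ whenever $i+j\le N$. A spatial derivative increases $i$ by one. By \eqref{prod} and the hypothesis on $\NN_j$, multiplication by a coefficient in \eqref{coef} does not change $i$, and it contributes the decay of that coefficient.

Write $Lh=G\pa_t^2h+L_1h$, where
\[
L_1h=(\pa_tG)\pa_th+\pa_t(Gw\pa_zh)+\pa_z(wGDh)+B_1Dh+B_0h+(0,ch_2).
\]
By \eqref{coef} and \eqref{Pi2},
\begin{equation}\label{L1}
\|L_1h\|_j\lesssim\tau^{-2}\big(\|\pa_th\|_{j+1}+A_j\|\pa_th\|_1\big)+\tau^{-3}\big(\|h\|_{j+2}+A_j\|h\|_2\big).
\end{equation}

{\bf Step 1.} We first show that
\begin{equation}\label{start}
h=O_3(\tau^{1/2}),\qquad\pa_th=O_3(1),\qquad\pa_t^2h=O_3(1),\qquad\lim_{t\to\infty}\pa_th=0.
\end{equation}
The bound $h=O_1(\tau^{1/2})$ follows by integrating $\pa_th$.

Let $\mathcal M(t):=\Pi G+I-\Pi$. The equation $\mathcal Mg=f$ is equivalent to
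\[
(I-\Pi)g=(I-\Pi)f,\qquad\Pi G\Pi g=\Pi f-\Pi G(I-\Pi)f.
\]
The operator $\Pi G\Pi$ is uniformly positive on solenoidal fields. Commuting with difference quotients and using \eqref{prod}, we find that $\mathcal M$ is invertible on $H^j$, with $\|\mathcal M^{-1}f\|_j\lesssim\|f\|_j+A_j\|f\|_0$. It is also of class $C^1$ in $t$.

Differentiating $h=\Pi h$ twice gives $(I-\Pi)\pa_t^2h=2(\pa_t\Pi)\pa_th+(\pa_t^2\Pi)h$. Together with the equation, this gives
\begin{equation}\label{htt}
\pa_t^2h=\mathcal M^{-1}\big\{F-\Pi L_1h+2(\pa_t\Pi)\pa_th+(\pa_t^2\Pi)h\big\}.
\end{equation}
By \eqref{Pi1}, the last term is bounded in $H^j$ by $\tau^{-1}\|h\|_{j+1}$. Hence \eqref{en} and \eqref{L1} show that $\|\pa_t^2h\|_{L^2H^j}\lesssim\NN_{j+2}$. Therefore $\pa_th$ is continuous, tends to zero, and is $O_2(1)$. Using \eqref{htt} again, $\pa_t^2h$ is continuous and $O_3(1)$. This proves \eqref{start}.

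{\bf Step 2.} We claim that if $\pa_t^rh=O_i(\tau^{-\mu_r})$ for $r=0,1,2$, then
\begin{equation}\label{gain}
\pa_t^2h=O_{i+3}(\tau^{-\mu}),\qquad\mu:=\min(3,\ \mu_2+1,\ \mu_1+2,\ \mu_0+3).
\end{equation}
Indeed, $h_2$ is the second component of $(\Pi-\Pi_\infty)h$. Differentiating twice and using \eqref{Pi1} gives the bound \eqref{gain} for $\pa_t^2h_2$.

For the first component, the equation $\Pi Lh=F$ gives
\[
G_{11}\pa_t^2h_1=F_1-G_{12}\pa_t^2h_2-(L_1h)_1-\big((\Pi-\Pi_\infty)Lh\big)_1.
\]
The first three terms on the right are $O_{i+3}(\tau^{-\mu})$, by the bound just proved and \eqref{L1}. In the last term \eqref{Pi1} gains a factor $\tau^{-1}$ over $Lh=G\pa_t^2h+L_1h$, so it obeys the same bound. Dividing by $G_{11}$ proves \eqref{gain}.

{\bf Step 3.} We apply \eqref{gain} four times. Whenever $\mu_2>1$ we may take $\mu_1=\mu_2-1$, by integrating from infinity. Whenever $\mu_1>1$ we may take $\mu_0=0$, by integrating from $T$. Starting from \eqref{start}, the exponents $(\mu_0,\mu_1,\mu_2)$ improve as follows:
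\[
(-\tfrac12,0,0)\to(-\tfrac12,0,1)\to(-\tfrac12,1,2)\to(0,\tfrac32,\tfrac52)\to(0,2,3).
\]
The final index is $i=3+4\cdot3=15$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
Existence and \eqref{lintame} follow from Lemmas \ref{energy} and \ref{decay}. If $h\in\X_3$ satisfies $h(T)=0$ and $\Pi Lh=0$, then $h\in\HH$. Integration by parts gives $\BB(h,h)=0$, so $h=0$ by Lemma \ref{coer}.
\end{proof}

\subsection{Proof of Proposition \ref{main}}
We apply Theorem \ref{NM} to
\[
\mathcal P(V):=\big(\F(U^0+V),\ \tr(U^0+V)\big).
\]
Take $N=2\ell+15$, and let $2\kappa$ be the constant of Proposition \ref{linear} for $N$ and $2K$. Choose $r\le\kappa$ so small that the thickness of $U:=U^0+V$ exceeds $1/(2K)$ on $\mathcal V$. Hypothesis (a) then follows from Lemma \ref{tame}.

If $V\in\X_\infty$ and $\|V\|_{\X_6}<r$, then $U$ is $2K$-admissible and Proposition \ref{linear} applies. Given $g=(F,\gamma_*,\zeta_*)\in\W_\infty$, let $V_*:=(\gamma_*,\Pi(t)\zeta_*)$. Then $\tr V_*=(\gamma_*,\zeta_*)$, and $\|V_*\|_{\X_j}\lesssim\|g\|_{\W_{j+3}}$ by \eqref{Pi1}. By \eqref{Fprime} and \eqref{interp},
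\[
\|F-\F'(U)V_*\|_{\Y_j}\lesssim\|g\|_{\W_{j+5}}+A_{j+5}\|g\|_{\W_0}.
\]
Let $h$ solve $\Pi Lh=F-\F'(U)V_*$ with $h(T)=0$, and set $\Psi(V)g:=V_*+h$. This is a right inverse of $\mathcal P'(V)$. By \eqref{lintame} and \eqref{interp},
\[
\|\Psi(V)g\|_{\X_j}\lesssim\|g\|_{\W_{j+20}}+A_{j+20}\|g\|_{\W_0},\qquad j\le2\ell.
\]
Since $\|U^0\|_{\X_{2\ell+25}}\le K$, this is hypothesis (b). Theorem \ref{NM} with $g=(0,Z)-\mathcal P(0)$ completes the proof. \qed

\section{Proof of the main theorems}\label{sec6}

\subsection{The Eulerian estimates}
We first return to the variables $(x,y)$.

\begin{lemma}\label{Eul}
Let $n\ge30$. Assume that $\F(U)=0$, $\sigma\ge1/K$ and $\eps:=\|U\|_{\X_{n+4}}\le K$. Let $\xi_\infty:=\lim_{t\to\infty}\xi$, and define
\begin{gather*}
b_\infty:=(b^{-1}+\gamma)^{-1},\qquad m_\infty:=m+\gamma',\qquad\sigma_\infty:=m_\infty-\pa_z\xi_\infty,\\
\Theta_\infty(z,v):=\big(z-(\xi_\infty-\overline{\xi_\infty})/m_\infty,\ v\big).
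\end{gather*}
Then the solution given by Proposition \ref{change} satisfies \eqref{damp1}--\eqref{damp2} for $t\ge T$, with
\begin{equation}\label{ominf}
\omega_\infty(x,y)=-(1/\sigma_\infty)\big(\Theta_\infty^{-1}(x,b_\infty(y))\big),\qquad\|\omega_\infty+b'\|_{H^n}\lesssim\eps.
\end{equation}
\end{lemma}

\begin{proof}
We have $m_\infty=\overline\sigma\ge1/K$, so $b_\infty$ is well defined. Moreover $\|b_\infty-b\|_{n+4}\lesssim\eps$ and $|b_\infty'|_{n+2}\lesssim1$. The definition of the norm and \eqref{Pi2} give
\[
\|\xi-\xi_\infty\|_{n+4}+\|\eta\|_{n+3}\lesssim\eps/\tau,\qquad\|w\|_{n+3}+\|D\eta\|_{n+3}\lesssim\eps/\tau^2.
\]
The constraint \eqref{sol} can be written as $t\eta=\xi-\overline\xi+\pa_z^{-1}\eta_v$. Let $r:=b_\infty(Y)-v$. By Taylor's formula, $r=\eta/m_\infty+O(\eta^2)$ in $H^{n+1}$. Hence
\[
\|r\|_{n+1}+\big\|tr-(\xi_\infty-\overline{\xi_\infty})/m_\infty\big\|_{n+1}\lesssim\eps/\tau.
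\]
The map from $(z,v)$ to $(x-tb_\infty(y),b_\infty(y))$ is the diffeomorphism $\Theta_t(z,v)=(z-tr,v+r)$. We have just shown that $\|\Theta_t-\Theta_\infty\|_{n+1}\lesssim\eps/\tau$. The Jacobians of $\Theta_t$ and $\Theta_\infty$ are $\sigma b_\infty'(Y)$ and $\sigma_\infty/m_\infty$, and both are bounded below.

In the variables $(z,v)$ we have $u^x-b_\infty(y)=w-r$ and $u^y=D\eta$. By \eqref{chain},
\[
\omega=-\sigma^{-1}(1+\Lambda w)+(\pa_z-\eta_z\sigma^{-1}\Lambda)D\eta.
\]
Since $\Lambda$ costs one factor of $\tau$, it follows that
\[
\big\|\omega+b_\infty'(Y)-(1/m_\infty-1/\sigma_\infty)\big\|_{n+1}\lesssim\eps/\tau,\qquad\|1/m_\infty-1/\sigma_\infty\|_{n+1}\lesssim\eps.
\]
We compose with $\Theta_t^{-1}$ and then with $(x,y)\mapsto(x,b_\infty(y))$. Lemma \ref{comp} gives \eqref{ominf}, the bound on $\omega^\sharp$, and
\[
\|(u^x-b_\infty)^\sharp\|_{H^{n+1}}+\tau\|(u^y)^\sharp\|_{H^{n+1}}\lesssim\eps/\tau.
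\]

Averaging \eqref{euler} in $x$ and using $\overline{u^y}=0$, we obtain
\[
\pa_t\overline{u^x}=-\pa_y\overline{(u^x-b_\infty)^\sharp(u^y)^\sharp}.
\]
The right-hand side is $O(\eps\tau^{-3})$ in $H^n$, and integration from infinity bounds $\overline{u^x}-b_\infty$. Finally, \eqref{chain} and \eqref{acc} give $\|\nabla^2p\|_{L^\infty}\lesssim\tau|a|_1\lesssim\eps\tau^{-2}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

{\bf Step 1.} We prove (i) and (ii). By Lemma \ref{comp}, $g:=Y_\rho-b^{-1}$ satisfies $\|g\|_{n+30}\lesssim\eps$. Let
\[
\gamma:=\overline g,\qquad\eta_0:=g-\overline g,\qquad\xi_0:=-\pa_z^{-1}\pa_v\eta_0.
\]
Then $Z:=(\gamma,\xi_0,\eta_0)$ belongs to $\ZZ_{n+29}$ for $T=0$, with norm $O(\eps)$. Proposition \ref{main}, with $U^0=0$ and $\ell=n+4$, gives $U$ with $\F(U)=0$, $\tr U=Z$ and $\|U\|_{\X_{n+4}}\lesssim\eps$. Since $b^{-1}+\gamma=\overline{Y_\rho}$, part (ii) follows from Lemma \ref{Eul}.

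At $t=0$ we have $z=x$ and $Y=Y_\rho$. So the particle starting at $q$ lies in the layer $v=\rho(q)$, and it stays there. Therefore $\pa_t\Phi_t(q)-(\rho(q),0)$ equals $(w,D\eta)$ evaluated along its path. This is $O(\eps\tau^{-2})$ in $L^2_q\cap L^\infty_q$, and \eqref{speed} follows. If $\bar\eps$ is small, the solution satisfies \eqref{class}.

{\bf Step 2.} Let $\Phi,\Phi'$ be area preserving diffeomorphisms with bounded vertical displacement, such that $J=\Phi'-\Phi\in L^2\cap L^\infty$. Assume that $\nabla p\in L^2$ and $\nabla^2p\in L^\infty$. We claim that
\begin{equation}\label{bren}
|\langle\nabla p\circ\Phi,J\rangle|\le\tfrac12\|\nabla^2p\|_{L^\infty}\|J\|_{L^2}^2.
\end{equation}
By Taylor's formula, $p\circ\Phi'-p\circ\Phi$ is integrable, and it suffices to show that its integral vanishes. Let $\chi_R=\chi(y/R)$, where $\chi\in C_c^\infty(-2,2)$ equals $1$ on $[-1,1]$. Since both maps preserve area,
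\[
\int_\Omega(\chi_R\circ\Phi')\,(p\circ\Phi'-p\circ\Phi)=-\int_\Omega(\chi_R\circ\Phi'-\chi_R\circ\Phi)\,p\circ\Phi.
\]
For large $R$ the right-hand side is bounded by
\[
CR^{-1}\|p\|_{L^2(|y|\le4R)}\|J\|_{L^2(|y|\ge R/2)}.
\]
By Poincar\'e's inequality $\|p\|_{L^2(|y|\le4R)}=O(R)$, so this tends to zero. The claim follows.

{\bf Step 3.} We prove (iv). Integrating by parts in time along each path, and using $\pa_t^2\Phi=-\nabla p\circ\Phi$, the difference of the actions equals
\[
\int_0^{t_1}\big\{\|\pa_tJ\|_{L^2}^2+2\langle\nabla p\circ\Phi,J\rangle\big\}\,dt.
\]
By \eqref{bren}, \eqref{class} and \eqref{hardy0}, this is at least $\frac12\int_0^{t_1}\|\pa_tJ\|_{L^2}^2\,dt$.

For (iii), let $(u',p')$ be another solution satisfying \eqref{class}, with flow $\Phi'$. On bounded time intervals both flows differ from $(x+tb(y),y)$ by functions in $L^2\cap L^\infty$. Let $J:=\Phi'-\Phi$ and $d(t):=\frac12\|J\|_{L^2}^2$, so that $d(0)=d'(0)=0$. Applying \eqref{bren} to $p$ and to $p'$, we get
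\[
d''=\|\pa_tJ\|_{L^2}^2+\langle\nabla p\circ\Phi-\nabla p'\circ\Phi',J\rangle\ge\|\pa_tJ\|_{L^2}^2-\frac{\|J\|_{L^2}^2}{8\tau^2}.
\]
By \eqref{hardy0}, $d'(t)\ge\frac12\int_0^t\|\pa_tJ\|_{L^2}^2$. If $J\not\equiv0$, then $d$ grows at least linearly. But \eqref{class} gives $d(t)=o(t)$. Hence $\Phi'=\Phi$. \qed

\subsection{Proof of Theorem \ref{thm2}}
We first find the function $\xi_\infty$ that corresponds to $f$ under \eqref{ominf}. The function $e(x,v):=-m(v)f(x,b^{-1}(v))-1$ belongs to $H^\infty$, has zero average in $x$, and satisfies $\inf(1+e)>0$. So $z=x+\pa_x^{-1}e(x,v)$ can be inverted as $x=x_*(z,v)$. Let $\xi_*:=m\cdot(z-x_*)\in H^\infty$. Then
\[
\int_\T(z-x_*)\,dz=\int_\T(\pa_x^{-1}e)(1+e)\,dx=0,\qquad m-\pa_z\xi_*=-1/f(x_*,b^{-1}(v)).
\]
Hence \eqref{ominf}, with $\gamma=0$ and $\xi_\infty=\xi_*$, gives exactly $f$.

Let $U^0:=(0,\zeta^0)$, where $\zeta^0=(\xi^0,\eta^0):=\Pi(t)(\xi_*,0)$. By Lemma \ref{PiLem}, for all $i,j\geq 0$,
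\[
\|\pa_t^i(\xi^0-\xi_*)\|_j\lesssim\tau^{-2-i},\qquad\|\pa_t^i\eta^0\|_j\lesssim\tau^{-1-i}.
\]
So each norm $\|U^0\|_{\X_j}$ is bounded uniformly in $T$, and $\sigma^0$ is bounded below for large $T$. Thus \eqref{hyp} holds with a fixed $K$ once $T$ is large.

By \eqref{acc}, in every Sobolev norm $a_1=O(\tau^{-4})$ and $a_2=O(\tau^{-3})$. Therefore $\alpha_1=O(\tau^{-4})$, and
\[
\F(U^0)=(\alpha_1,0)+(\Pi-\Pi_\infty)\alpha=O(\tau^{-4}).
\]
In other words, $\|\F(U^0)\|_{\Y_j}\lesssim T^{-1}$ for every $j$.

We apply Proposition \ref{main} with $\ell=n+4$ and $Z=\tr U^0$. It gives an exact solution with $\gamma=0$ and $\|\xi_\infty-\xi_*\|_{n+4}\lesssim T^{-1}$. Lemma \ref{Eul} gives \eqref{damp1}--\eqref{damp2}, and \eqref{ominf} together with Lemma \ref{comp} gives $\|\omega_\infty-f\|_{H^n}\lesssim T^{-1}$. \qed

\subsection{Proof of Theorem \ref{thm3}}
Take $T=0$. For small $U$, not necessarily a solution, let $\mathcal U(U):=u(0)-(b,0)$, where $u$ is the field of Proposition \ref{change}. Then $\mathcal U(U)$ is divergence free. By Lemma \ref{comp}, $\mathcal U$ is Lipschitz from a small ball of $\X_{n+4}$ to $H^n$. The linearizations at $U=0$ are
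\[
\F'(0)U=\Pi(\xi_{tt}/m,\ m\eta_{tt}),\qquad
\mathcal U'(0)U=\big((\xi_t-\gamma-\eta)/m,\ \eta_t\big)(0,x,b(y)).
\]

{\bf Step 1.} We show that for every $F\in\Y_\infty$ and every divergence free $u_*\in H^\infty$ there is $U\in\X_\infty$ with
\begin{equation}\label{surj}
\F'(0)U=F,\qquad\mathcal U'(0)U=u_*,
\end{equation}
and that each norm of $U$ is bounded by finitely many norms of $F$ and $u_*$.

At $U=0$, Proposition \ref{linear} applies for every $N$. Subtracting the solution it provides, we may assume that $F=0$. Let $(u,p)$ solve the linearized Euler equations with data $u_*$. In the variables $z=x-tb(y)$, $v=b(y)$ these equations read
\[
\pa_tu^x+u^y/m=-\pa_zp,\qquad m\pa_tu^y=-\Lambda p,\qquad m\pa_zu^x+\Lambda u^y=0.
\]
Here $\overline{u^y}=0$, and $\overline{u^x}$ does not depend on time. Define
\[
\gamma:=-m\overline{u^x},\qquad\eta:=-\int_t^\infty u^y\,dt',\qquad\xi:=-\pa_z^{-1}\Lambda\eta.
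\]
Then $\zeta=(\xi,\eta)$ is solenoidal, $\eta_t=u^y$, and $\xi_t=mu^x+\gamma+\eta$. Hence $\mathcal U'(0)U=u_*$ and
\[
(\xi_{tt}/m,\ m\eta_{tt})=-(\pa_z,\Lambda)p,
\]
so that $\F'(0)U=0$. By $(L)$, in every Sobolev norm $\zeta=O(1)$ and $\pa_t\zeta=O(\tau^{-1})$. Lemma \ref{decay}, linearized at $0$ and with $\NN_j$ a suitable Sobolev norm of $u_*$, shows that $U\in\X_\infty$ with the required bounds.

{\bf Step 2.} Write $u_0=\eps u_*$. After a mollification, which changes $u_0$ by less than $\eps^M$ in $H^n$, we may assume that $u_*\in H^\infty$ and $\|u_*\|_{H^s}\le1$. We look for
\[
U^0(\lambda)=\sum_{i=1}^{M-1}\lambda^iU_i,\qquad U_i\in\X_\infty.
\]
For small $\lambda$, the curves $\F(U^0(\lambda))$ and $\mathcal U(U^0(\lambda))$ are smooth with values in every $\Y_j$ and $H^j$. Their Taylor coefficients of order $i$ are $\F'(0)U_i$ and $\mathcal U'(0)U_i$, plus terms that depend only on $U_1,\dots,U_{i-1}$. These extra terms belong to $\Y_\infty$ and to the divergence free fields in $H^\infty$, respectively. By \eqref{surj} we can choose the $U_i$ successively so that
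\[
\|\F(U^0(\lambda))\|_{\Y_{n+26}}+\|\mathcal U(U^0(\lambda))-\lambda u_*\|_{H^n}\lesssim\lambda^M,\qquad\|U^0(\lambda)\|_{\X_{2n+33}}\lesssim\lambda.
\]
Only finitely many norms of $u_*$ enter this construction, and this determines $s$.

We set $\lambda=\eps$ and apply Proposition \ref{main} with $\ell=n+4$ and $Z=\tr U^0$. It gives $U$ with $\F(U)=0$ and $\|U-U^0\|_{\X_{n+4}}\lesssim\eps^M$. Hence $\|\mathcal U(U)-u_0\|_{H^n}\lesssim\eps^M$. Since $\|U\|_{\X_{n+4}}\lesssim\eps$, Lemma \ref{Eul} gives \eqref{damp1}--\eqref{damp2}. \qed

\end{document}
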